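\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}

\title{Quantum symmetries of the free skew field\\ and Noether's problem for Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
We prove that every finite-dimensional Hopf algebra, over an arbitrary field, acts faithfully on a division algebra. This settles an existence problem recorded by Cuadra and Etingof. The division algebra is the free skew field on an inner faithful module, and the action is Hopf--Galois. We also show that the invariants form again a free skew field, with rank given by Schreier's formula. In particular, the free Noether problem has a positive answer for finite groups in every characteristic.
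\end{abstract}

\section{Introduction}

Galois theory studies a field through its symmetries, and every finite group occurs as such a symmetry: it permutes the variables of a field of rational functions. Noether asked whether the invariants of this action form again a field of rational functions, and in general they do not \cite{Swa69,Sal84}. If finite groups are replaced by finite-dimensional Hopf algebras, even the existence of an action becomes a problem. Etingof and Walton showed that a semisimple Hopf algebra over $\mathbb{C}$ acting on a field always acts through a group \cite{EW14}, and the same holds for the Weyl algebras \cite{CEW15}.

It is then natural to allow all division algebras. Cuadra and Etingof \cite[Sec.~1]{CE17} point out that it is unknown whether every finite-dimensional Hopf algebra, or even every semisimple one, acts inner faithfully on some division algebra. Such actions have been constructed for duals of group algebras and twisted group algebras \cite{CE17}, and for small quantum groups and several other pointed families \cite{EN22}. We are not aware of a general solution. Every Hopf algebra does act on a free algebra, but the extension theorem of Skryabin and Van Oystaeyen \cite{SVO06} needs a classical ring of quotients, which free algebras lack.

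The noncommutative counterpart of a rational function field is the free skew field, or free field, of Amitsur and Cohn \cite{Coh06}. Noether's problem for linear actions of finite groups on it was studied by Klep, Pascoe, Podlogar and Vol\v{c}i\v{c} for abelian and certain solvable groups \cite{KPPV20}. Derksen and Vol\v{c}i\v{c} \cite{DV25} solved it for all finite groups $G$ of order invertible in the ground field: on $m$ variables, the invariants are free of rank $|G|(m-1)+1$. They also showed that freeness can fail for nonlinear actions. For invariants in the free algebra itself we refer to \cite{Kha78,FMP04}.

In this article we first show that a linear action of any finite-dimensional Hopf algebra $H$ extends from the free algebra to the free field. Next we prove that, if the action is inner faithful, it is Hopf--Galois and has a complete Galois correspondence. Finally we prove that the invariants, and all the intermediate skew fields, are free. There is no assumption on $H$ or on the ground field. Thus the existence problem is settled, and the theorem of Derksen and Vol\v{c}i\v{c} is extended both to modular group actions and to Hopf actions. Our skew fields are infinite-dimensional over their centers. We do not address the further questions of \cite{CE17} about central division algebras and quantum tori.

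The method has a parallel in the work of Bhowmick, D'Andrea and D{\k a}browski on the Standard Model \cite{BDD11}. They obtain genuine quantum symmetries by multiplying a manifold with a finite noncommutative space and letting the quantum group act on the finite factor only. Gauge potentials are then transformed by conjugation with a corepresentation, and its biunitarity makes the spectral action invariant. Our algebraic argument resembles this mechanism, though none of their theorems is needed. The finite factor is the regular module, the spectral action corresponds to the rank of a linear matrix, and biunitarity to the invertibility of a matrix together with its transpose. The free variables are realized as a generic gauge potential on the product, and Noether's problem is solved by fixing the gauge. The count of parameters follows Schreier's argument for subgroups of free groups, and is close in spirit to Schofield's work on quiver moduli \cite{Sch01}.

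The article is organized as follows. Sec.~\ref{sec:2} collects what we need about Hopf actions and free fields. In Sec.~\ref{sec:3} we state the main result, Theorem \ref{thm:main}, and discuss its consequences and two examples. In Sec.~\ref{sec:4} we take the product with a finite space and construct the action. Sec.~\ref{sec:5} contains the Galois correspondence, and Sec.~\ref{sec:6} completes the proof of Theorem \ref{thm:main}.

Throughout, $k$ is an arbitrary field and $\otimes$ is taken over $k$. All algebras, skew fields and homomorphisms are unital and over $k$. A skew field is \emph{generated} by a subset if no proper skew subfield contains both that subset and $k$. Two homomorphisms from a skew field that agree on generators are equal. For skew fields $E\subset D$, we write $D_E$ for $D$ as a right $E$-vector space and $[D:E]$ for its dimension. We denote by $H$ a Hopf algebra of finite dimension $n$ and by $K=H^*$ its dual. The antipode $S$ is bijective, and coproducts are written $\Delta(h)=h_1\otimes h_2$.

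\section{Hopf actions and free fields}\label{sec:2}

\subsection{Generalities on Hopf actions}

Our reference is \cite{Mon93}. An \emph{action} of $H$ on an algebra $A$ is a left module structure such that $h\cdot(aa')=(h_1\cdot a)(h_2\cdot a')$ and $h\cdot 1=\epsilon(h)1$. Equivalently, it is an algebra homomorphism $\rho:A\to A\otimes K$ making $A$ a right $K$-comodule. The smash product $A\#H$ is $A\otimes H$ with the rule $ha=(h_1\cdot a)h_2$, and $A$ is a left module over it.

\begin{df}
An $H$-module is \emph{inner faithful} if it is not annihilated by any nonzero Hopf ideal of $H$.
\end{df}

Let $V$ be an $H$-module with basis $x_1,\ldots,x_m$. We define $u_{ji}\in K$ by $\rho(x_i)=\sum_jx_j\otimes u_{ji}$, so that $\Delta(u_{ji})=\sum_lu_{jl}\otimes u_{li}$. A subbialgebra of $K$ is a Hopf subalgebra, because $K$ is finite-dimensional. Hence $V$ is inner faithful if and only if the $u_{ji}$ generate $K$ as an algebra, that is, if and only if $H$ acts faithfully on the tensor algebra $T(V)$. Both $u$ and its transpose are invertible, and we shall use the identity
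\begin{equation}\label{eq:bi}
\sum\nolimits_j u_{ji}\,S^{-1}(u_{lj})=\delta_{li}\,1\;.
\end{equation}
It plays the role that biunitarity has in \cite{BDD11}.

A \emph{left coideal subalgebra} is a subalgebra $B\subset H$ with $\Delta(B)\subset H\otimes B$. Then $A\#B$ is a subalgebra of $A\#H$, and we put
$$
A^B:=\{a\in A:\ b\cdot a=\epsilon(b)a\ \text{ for all }b\in B\}\;.
$$
The next lemma is standard (cf.~\cite{BCF90} and \cite[Sec.~8.3]{Mon93}).

\begin{lemma}\label{lemma:density}
Let $H$ act on a skew field $D$, let $B$ be a left coideal subalgebra, and put $E=D^B$.
\begin{itemize}
\item[i)] $E$ is a skew field, and $D\#B$ maps onto $\End(D_E)$. We have $[D:E]\leq\dim B$, with equality if and only if this map is bijective.
\item[ii)] For every finite-dimensional $B$-module $Y$, the right $E$-space $\Hom_B(Y,D)$ has dimension at most $\dim_kY$.
\end{itemize}
\end{lemma}

\begin{proof}
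$D$ is a simple module over the left Artinian ring $D\#B$, and its endomorphisms are the right multiplications by elements of $E$. By the Wedderburn--Artin theorem, $[D:E]$ is finite and $D\#B$ maps onto $\End(D_E)$. These two rings have left $D$-dimension $\dim B$ and $[D:E]$ respectively, which gives i).

We have $\Hom_B(Y,D)=\Hom_{D\#B}((D\#B)\otimes_BY,D)$. The induced module has dimension $\dim_kY$ over $D$, hence length at most $\dim_kY$. This gives ii).
\end{proof}

The extension $D^H\subset D$ is \emph{Hopf--Galois} if and only if $D\#H\to\End(D_{D^H})$ is bijective \cite[Sec.~8.3]{Mon93}. In that case the action is in particular faithful.

\begin{lemma}\label{lemma:closure}
Let $D$ be a skew field generated by a subset $Z$, and let $E'$ be a skew subfield. If $N\subset D$ is a finite-dimensional right $E'$-subspace with $1\in N$ and $ZN\subset N$, then $N=D$.
\end{lemma}

\begin{proof}
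The elements $a$ with $aN\subset N$ form a subalgebra containing $Z$. If such an $a$ is nonzero, then $aN=N$ by dimension, so $a^{-1}N=N$. Thus this subalgebra is $D$, and $D=D1\subset N$.
\end{proof}

\subsection{Free fields and linear pencils}

The \emph{free field} $\F=\F(V)$ is the universal skew field of fractions of $T(V)=k\langle x_1,\ldots,x_m\rangle$. We call $m$ its \emph{rank} and $x_1,\ldots,x_m$ \emph{free generators}. An $s\times s$ matrix over $T(V)$ is \emph{full} if it is not the product of an $s\times(s-1)$ and an $(s-1)\times s$ matrix. In particular, a matrix is full if some homomorphism from $T(V)$ to a skew field makes it invertible. We use the following two results.

\begin{thm}[\cite{Coh06,Lew74}]\label{thm:cohn}~
\begin{itemize}
\item[i)] Full matrices are invertible over $\F$. A homomorphism from $T(V)$ to an algebra extends to $\F$ if it sends all full matrices to invertible ones.
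\item[ii)] $\F$ embeds in the Mal'cev--Neumann skew field $k(\!(\Gamma)\!)$ of series with well-ordered support, where $\Gamma$ is the free group on $x_1,\ldots,x_m$ with a bi-invariant total order.
\end{itemize}
\end{thm}

Part i) is in \cite[Sec.~7.5]{Coh06}. It is enough there to test full matrices with entries of degree at most one. Indeed, every square matrix can be brought to this form by adding an identity block and applying elementary operations \cite[Sec.~5.8]{Coh06}.

\begin{lemma}\label{lemma:regular}
For every skew field $C$, the algebra $\F\otimes C$ embeds in a skew field. If $m\geq2$, the center of $\F$ is $k$.
\end{lemma}

\begin{proof}
Expanding in a $k$-basis of $C$, one sees that the natural homomorphism $k(\!(\Gamma)\!)\otimes C\to C(\!(\Gamma)\!)$ is injective. If a series commutes with $x_i$, conjugation by $x_i$ is an order automorphism of its well-ordered support, and so fixes the support pointwise. The support of a central element therefore lies in the center of $\Gamma$, which is trivial for $m\geq2$.
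\end{proof}

A \emph{pencil} $L$ is a family of linear maps $A_0,\ldots,A_m:P\to Q$ between finite-dimensional $k$-spaces. For elements $z_1,\ldots,z_m$ of a skew field $D$, and $z_0:=1$, it defines the right $D$-linear map
$$
L(z):=\sum\nolimits_{i=0}^mA_i\otimes z_i:\ P\otimes D\to Q\otimes D\;.
$$
The \emph{defect} of a subspace $P'\subset P$ is $\delta_L(P'):=\dim P'-\dim\sum_iA_iP'$. The \emph{support} of $\ker L(z)$ is the smallest subspace $P_0\subset P$ with $\ker L(z)\subset P_0\otimes D$. It is spanned by the vectors $(\id\otimes\lambda)\xi$, where $\xi\in\ker L(z)$ and $\lambda:D\to k$ is linear.

\begin{df}
We say that $z_1,\ldots,z_m\in D$ \emph{have dual derivations} if there are $k$-linear derivations $\partial_i:D\to D\otimes D$ with $\partial_i(z_j)=\delta_{ij}\,1\otimes1$. The bimodule structure is $a(b\otimes c)d=ab\otimes cd$.
\end{df}

The next two statements are included with proofs for convenience. The rank formula for the free field is due to Fortin and Reutenauer \cite{FR04}, and the use of derivations is an algebraic version of an argument of Mai, Speicher and Yin \cite{MSY23}.

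\begin{lemma}\label{lemma:kernel}
Suppose that $z_1,\ldots,z_m$ have dual derivations, and let $P_0$ be the support of $\ker L(z)$. Then
$$
\dim_D\ker L(z)=\delta_L(P_0)=\max\nolimits_{P'\subset P}\delta_L(P')\;,
$$
and every subspace of maximal defect contains $P_0$.
\end{lemma}

\begin{proof}
For any $P'$, the restriction of $L(z)$ to $P'\otimes D$ has kernel of dimension at least $\delta_L(P')$. So all the claims follow once we know that $\dim\ker L(z)=\delta_L(P_0)$.

To prove this we may assume $P=P_0$ and $Q=\sum_iA_iP_0$, and we must show that $L(z)$ is onto. Choose bases, and let $\eta$ be a row vector over $D$ with $\eta L(z)=0$. For $\xi\in\ker L(z)$ and $i\geq1$, apply $\partial_i$ to $L(z)\xi=0$ and multiply by $\eta$ on the left. The term containing $\partial_i\xi$ disappears, and we get
$$
\sum\nolimits_p(\eta A_i)_p\otimes\xi_p=0\qquad\text{in }D\otimes D\;.
$$
Applying $\id\otimes\lambda$ shows that $\eta A_i$ vanishes on the support, which is $P$. So $\eta A_i=0$ for $i\geq1$, and then $\eta A_0=\eta L(z)=0$. Since $Q=\sum_iA_iP$, we conclude that $\eta=0$.
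\end{proof}

\begin{prop}\label{prop:hopfian}~
\begin{itemize}
\item[i)] Elements $z_1,\ldots,z_m\in D$ having dual derivations are free generators of the skew subfield that they generate.
\item[ii)] Any $m$ elements that generate a free field of rank $m$ have dual derivations.
\end{itemize}
\end{prop}

\begin{proof}
We first treat the generators $x_j$ of $\F$. For fixed $i$, the assignment
$$
x_j\mapsto\begin{pmatrix}x_j&\delta_{ij}\,1\otimes1\\0&x_j\end{pmatrix}\in\begin{pmatrix}\F&\F\otimes\F\\0&\F\end{pmatrix}
$$
sends a full matrix to a triangular one with invertible diagonal blocks. It therefore extends to $\F$, and its upper right entry is the required derivation $\partial_i$.

By Lemma \ref{lemma:kernel} over $\F$, a full square pencil $L(x)$ has maximal defect $0$. By the same lemma over $D$, $L(z)$ is invertible. So $x_j\mapsto z_j$ extends to an embedding $\F\to D$, which proves i).

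Now let $z_1,\ldots,z_m$ generate $\F$. The derivation $d=(\partial_1,\ldots,\partial_m)$ takes values in $(\F\otimes\F)^m$, the free $\F\otimes\F^{\mathrm{op}}$-module with basis $dx_1,\ldots,dx_m$. The elements $a$ such that $da$ lies in the submodule generated by the $dz_j$ form a skew subfield, hence all of $\F$. Thus $dz_1,\ldots,dz_m$ generate this free module. By Lemma \ref{lemma:regular}, $\F\otimes\F^{\mathrm{op}}$ embeds in a skew field, so a one-sided inverse of a square matrix over it is two-sided. Hence the $dz_j$ form a basis. The coordinates of $d$ in this basis are dual derivations for the $z_j$.
\end{proof}

\section{Quantum symmetries of the free field}\label{sec:3}

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $H$ be a finite-dimensional Hopf algebra over a field $k$. Let $V$ be an inner faithful $H$-module of finite dimension $m\geq2$, and put $\F=\F(V)$.
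\begin{itemize}
\item[i)] The action of $H$ on $T(V)$ extends uniquely to $\F$.
\item[ii)] The extension $\F^H\subset\F$ is Hopf--Galois. The map $B\mapsto\F^B$ is a bijection from the left coideal subalgebras of $H$ to the skew fields between $\F^H$ and $\F$, and $[\F:\F^B]=\dim B$.
\item[iii)] Each $\F^B$ is a free field of rank $(m-1)\dim B+1$. In particular, $\F^H$ is free of rank
$$
(m-1)\dim H+1\;.
$$
\item[iv)] There is an $H$-submodule $W\subset\F$, isomorphic to $H^*$, such that the multiplication $W\otimes\F^H\to\F$ is bijective.
\end{itemize}
\end{thm}

\begin{proof}
See Sec.~\ref{sec:6}.
\end{proof}

Taking $V=H\oplus k$ settles the existence problem, and taking $H=kG$ settles the free Noether problem.

\begin{cor}
Every finite-dimensional Hopf algebra has a Hopf--Galois action, hence a faithful and inner faithful one, on a division algebra.
\end{cor}

\begin{cor}
For every field $k$ and every finite subgroup $G\subset GL_m(k)$, the invariants of $G$ in the free field of rank $m$ form a free field of rank $|G|(m-1)+1$.
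\end{cor}

The case $m=1$ of the last corollary is the equality $k(x)^G=k(x^{|G|})$. We can also realize all Hopf algebras over a single skew field. Let $\F_\infty$ be the free field of countable rank, that is, the union of the free fields on the initial segments of a sequence of variables.

\begin{cor}
Every finite-dimensional Hopf algebra $H$ has a Hopf--Galois action on $\F_\infty$ whose skew field of invariants is isomorphic to $\F_\infty$.
\end{cor}

\begin{proof}
Choose $V$ and $W$ as in Theorem \ref{thm:main}. Let $t_1,t_2,\ldots$ be invariant variables, and put $\F_j=\F(V\oplus kt_1\oplus\cdots\oplus kt_j)$ and $E_j=\F_j^H$. For a basis $w_1,\ldots,w_n$ of $W$, there are $\tau_i\in\F_0\#H$ with $\tau_i\cdot w_l=\delta_{il}$. They act right $E_j$-linearly on $\F_j$, so the $w_l$ remain independent over $E_j$. Thus $\F_j=W\otimes E_j$.

Left multiplication by $t_j$ commutes with $H$, so it is given by an element of $\End_H(W)\otimes E_j$. Since $\dim\End_H(W)=n$, this element has $n$ coordinates in $E_j$. Take free generators of $E_0$ and the coordinates of $t_1,\ldots,t_j$, and let $E'$ be the skew field that they generate. Lemma \ref{lemma:closure} gives $WE'=\F_j$, so $E'=E_j$. The number of these generators is $n(m+j-1)+1$, the rank of $E_j$. They are therefore free by Prop.~\ref{prop:hopfian}. Passing to the union, $\bigcup_jE_j$ is free of countable rank, and $\bigcup_j\F_j$ has dimension $n$ over it.
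\end{proof}

\subsection{Two special cases}

In both examples $V$ has basis $x,y$, with $x$ invariant. We put $z=yx^{-1}$, so that $\F$ is generated by $x$ and $z$.

First let $k$ have characteristic $p$, and let a generator of $G=\mathbb{Z}/p$ act by $y\mapsto y+x$, that is, by $z\mapsto z+1$. The $p+1$ elements
$$
z^p-z\;,\qquad q_i:=(\mathrm{ad}\,z)^i(x)\quad(0\leq i<p)
$$
are invariant. Let $E'$ be the skew field that they generate. Since $xz^j=\sum_i(-1)^i\binom{j}{i}z^{j-i}q_i$, Lemma \ref{lemma:closure} gives $\F=\sum_{j<p}z^jE'$. So $E'=\F^G$. By Theorem \ref{thm:main} and Prop.~\ref{prop:hopfian}, these elements are free generators.

Next let $\mathrm{char}\,k\neq2$, and let $H$ be Sweedler's four-dimensional Hopf algebra. It is generated by a group-like $g$ and by $\nu$, with $g^2=1$, $\nu^2=0$, $g\nu=-\nu g$ and $\Delta(\nu)=\nu\otimes1+g\otimes\nu$. Put $g\cdot y=-y$ and $\nu\cdot y=x$. Then $g\cdot z=-z$ and $\nu\cdot z=1$. For $B=k1+k\nu$, the elements $x$, $z^2$ and $q:=zx-xz$ lie in $\F^B$. The same argument, with the spanning set $1,z$, shows that they generate $\F^B$ freely. Since $g$ fixes $x$ and $z^2$ and changes the sign of $q$, repeating it with the spanning set $1,q$ shows that
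$$
x\;,\qquad z^2\;,\qquad q^2\;,\qquad qxq\;,\qquad qz^2q
$$
are free generators of $\F^H$.

\section{The product with a finite space}\label{sec:4}

In this section $V$ is any finite-dimensional $H$-module, $\F=\F(V)$, and $\rho:T(V)\to\F\otimes K$ is the coaction.

\subsection{Invariance of the rank}

We extend the matrix $u$ by $u_{00}=1$ and $u_{0i}=u_{i0}=0$ for $i\geq1$. For a pencil $L=(A_i)$ and a finite-dimensional left $K$-module $Y$, let $L^Y$ be the pencil from $Y\otimes P$ to $Y\otimes Q$ with coefficients
$$
A_j^Y:=\sum\nolimits_iu_{ji}\otimes A_i\qquad(j=0,\ldots,m)\;.
$$
Thus $L^Y(x)$ is the matrix $\rho(L(x))$, with $K$ acting on $Y$. The formula for $\Delta(u_{ji})$ gives $(L^Y)^{Y'}=L^{Y'\otimes Y}$. All kernels below are those of pencils evaluated at $x$. A $K$-linear map $Y\to Y'$ sends $\ker L^Y$ into $\ker L^{Y'}$, and hence sends support into support.

We take $Y=K$, acting by left multiplication. By \eqref{eq:bi}, for $f\in K$ and $p\in P$ we have
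$$
\sum\nolimits_jA_j^K\bigl(S^{-1}(u_{lj})f\otimes p\bigr)=f\otimes A_lp\;.
$$
Therefore $\sum_jA_j^K(K\otimes P')=K\otimes\sum_lA_lP'$, and
\begin{equation}\label{eq:defect}
\delta_{L^K}(K\otimes P')=n\,\delta_L(P')\qquad\text{for all }P'\subset P\;.
\end{equation}

\begin{prop}\label{prop:rank}
For every pencil $L$, we have $\dim\ker L^K=n\dim\ker L$.
\end{prop}

\begin{proof}
The inequality $\geq$ follows from \eqref{eq:defect} and Lemma \ref{lemma:kernel}. Put $c=\dim\ker L^K$, and let $P_0\subset K\otimes P$ be the support of $\ker L^K$, so that $\delta_{L^K}(P_0)=c$. It is enough to prove that $P_0$ has the form $K\otimes P'$, since then $c=n\,\delta_L(P')\leq n\dim\ker L$.

The map $U:K\otimes K\to K\otimes K$ given by $U(f\otimes f')=f_1\otimes f_2f'$ is bijective, with inverse $f\otimes f'\mapsto f_1\otimes S(f_2)f'$. It intertwines left multiplication on the first factor with the diagonal action. So, once the finite factor $K$ is present, a second application of the coaction is just a conjugation: $U$ identifies $(L^K)^K$ with $n$ copies of $L^K$. This is the counterpart of the identity behind the invariance of the spectral action in \cite[Sec.~4.2]{BDD11}. It gives
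$$
\dim\ker L^{K\otimes K}=nc\;.
$$
By \eqref{eq:defect} applied to $L^K$, the subspace $K\otimes P_0$ has defect $nc$ for $L^{K\otimes K}$. By Lemma \ref{lemma:kernel}, it contains the support of $\ker L^{K\otimes K}$. Since $\Delta:K\to K\otimes K$ is $K$-linear, we obtain
\begin{equation}\label{eq:coideal}
(\Delta\otimes\id)P_0\subset K\otimes P_0\;.
\end{equation}
Right multiplications on $K$ are also $K$-linear, so they preserve $P_0$.

We finish with the usual argument for Hopf modules. Put $P'=(\epsilon\otimes\id)P_0$. Applying $\id\otimes\epsilon\otimes\id$ to \eqref{eq:coideal} gives $P_0\subset K\otimes P'$. Conversely, let $\sum f\otimes p\in P_0$. By \eqref{eq:coideal} and stability under right multiplications, $P_0$ contains
$$
\sum f_2S^{-1}(f_1)\otimes p=1\otimes\sum\epsilon(f)p\;.
$$
Thus $1\otimes P'\subset P_0$, and so $K\otimes P'\subset P_0$.
\end{proof}

\begin{cor}\label{cor:extend}
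The action of $H$ on $T(V)$ extends uniquely to $\F$.
\end{cor}

\begin{proof}
Let $L(x)$ be a full $s\times s$ pencil. By Prop.~\ref{prop:rank}, left multiplication by $\rho(L(x))$ on $(\F\otimes K)^s$ is injective. It is right $\F$-linear, hence bijective, and so $\rho(L(x))$ is invertible over $\F\otimes K$. By Theorem \ref{thm:cohn}, $\rho$ extends to a homomorphism $\F\to\F\otimes K$. The two comodule axioms, as well as uniqueness, are equalities between homomorphisms from $\F$ that agree on $V$.
\end{proof}

\subsection{The generic gauge potential}\label{sec:potential}

Fix a left coideal subalgebra $B$ of dimension $r$. The finite space is now $B^*$, which is a left $B$-module by $(bc)(b')=c(b'b)$. Let $\G=\F(V\otimes B^*)$ be the free field of rank $mr$, and denote by $[v,c]$ the element $v\otimes c$ of $\G$. We form the product
$$
\HH:=B^*\otimes\G=\Hom_k(B,\G)\;,\qquad\A:=\End(B^*)\otimes\G=\End(\HH_{\G})\;,
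$$
with $B$ acting on the finite factor only. For $v\in V$, we define $X(v)\in\A$ by
\begin{equation}\label{eq:X}
\bigl(X(v)c\bigr)(b):=[\,b_1\cdot v,\;b_2c\,]\qquad(c\in B^*,\ b\in B)\;.
\end{equation}

\begin{prop}\label{prop:potential}
$X$ extends to a homomorphism $\F\to\A$ satisfying
\begin{equation}\label{eq:cov}
b\,X(a)=X(b_1\cdot a)\,b_2\qquad(a\in\F,\ b\in B)\;.
\end{equation}
Thus $\HH$ is a left $\F\#B$-module, and the action is right $\G$-linear.
\end{prop}

\begin{proof}
First, $X$ extends to a homomorphism $T(V)\to\End(B^*)\otimes T(V\otimes B^*)$. Consider the homomorphism $T(V\otimes B^*)\to\F$ given by $[v,c]\mapsto c(1)v$. It sends $X(x_i)$ to $\sum_ju_{ji}\otimes x_j$, where $K$ acts on $B^*$ by $(fc)(b)=f(b_1)c(b_2)$. The specialization of $X$ therefore factors through $\rho$, and inverts every full matrix by Cor.~\ref{cor:extend}. Hence $X$ sends full matrices to full matrices over $T(V\otimes B^*)$, which are invertible over $\G$. So $X$ extends to $\F$.

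For $a=v\in V$, both sides of \eqref{eq:cov}, applied to $c\in B^*$ and evaluated at $b'\in B$, equal $[\,b'_1b_1\cdot v,\;b'_2b_2c\,]$.

For general $a$, note that $\Hom_k(B,\A)$ is a left module over the convolution algebra $\Hom_k(H,\A)$ and a right $\A$-module, and that the two actions commute. Let $\pi\in\Hom_k(B,\A)$ be the action of $B$ on $\HH$. Let $\widetilde X:\F\to\Hom_k(H,\A)$ be the homomorphism $\widetilde X(a)(h)=X(h\cdot a)$. Then \eqref{eq:cov} reads $\pi X(a)=\widetilde X(a)*\pi$. The elements $a$ satisfying this equation form a subalgebra closed under inverses. It contains $V$, so it equals $\F$.
\end{proof}

\section{The Galois correspondence}\label{sec:5}

From now on, $V$ is inner faithful and $m\geq2$. The argument of this section follows the pattern known for outer actions on prime rings (cf.~\cite{MY03,FMP04}).

\begin{lemma}\label{lemma:outer}
Every $\F$-subbimodule of $\F\#H$ has the form $\F\otimes H'$ for a $k$-subspace $H'\subset H$.
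\end{lemma}

\begin{proof}
Put $E=\F^H$, and let $C$ be the centralizer of $E$ in $\F$. We claim that $C=k$. Right multiplications by elements of $C$ belong to $\End(\F_E)$, which has left $\F$-dimension at most $n$.

Right multiplications by $k$-independent elements $c_i$ are left $\F$-independent. Otherwise, take a shortest relation $\sum_id_i\,a\,c_i=0$ valid for all $a\in\F$, normalized by $d_1=1$. Replacing $a$ by $a'a$ and subtracting $a'$ times the relation gives a shorter one, with coefficients $d_ia'-a'd_i$. So all the $d_i$ are central, hence in $k$, and $a=1$ gives a contradiction.

Thus $\dim_kC\leq n$. For an algebraic closure $\bar k$ of $k$, the algebra $C\otimes\bar k$ is a domain by Lemma \ref{lemma:regular}. It is finite-dimensional over $\bar k$, so $C=k$.

It follows that $\F$ is a simple $\F$-$E$-bimodule with endomorphism ring $k$. In $\F\#H$, the elements of $E$ commute with $H$. So $\F\#H=\F\otimes H$ is a direct sum of copies of this simple bimodule, and its $\F$-$E$-subbimodules are exactly the spaces $\F\otimes H'$.
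\end{proof}

\begin{prop}\label{prop:galois}
For every left coideal subalgebra $B$, the map $\F\#B\to\End(\F_{\F^B})$ is bijective. Every skew field between $\F^H$ and $\F$ equals $\F^B$ for a unique $B$.
\end{prop}

\begin{proof}
By Lemma \ref{lemma:outer}, the annihilator of $\F$ in $\F\#H$ is of the form $\F\otimes H'$. Since $H$ acts faithfully on $T(V)$, we have $H'=0$. The first assertion now follows from Lemma \ref{lemma:density}. It also shows that $\F^B$ determines $B$.

Let $\F^H\subset E'\subset\F$ be a skew field. Then $\End(\F_{E'})$ is a subalgebra of $\End(\F_{\F^H})=\F\#H$ containing $\F$. By Lemma \ref{lemma:outer}, it equals $\F\otimes B$, where $B=H\cap\End(\F_{E'})$ is a subalgebra of $H$. For $b\in B$ and $a\in\F$, we have $(b_1\cdot a)\otimes b_2=ba\in\F\otimes B$. If $f\in K$ vanishes on $B$, then $b_1f(b_2)$ annihilates $\F$ and so is zero. Hence $\Delta(b)\in H\otimes B$. Finally, the commutant of $\End(\F_{E'})$ consists of the right multiplications by $E'$, and that of $\F\#B$ consists of the right multiplications by $\F^B$. So $E'=\F^B$.
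\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:6}

It remains to describe $E:=\F^B$, where $B$ is a left coideal subalgebra of dimension $r$. We first choose a convenient gauge, which is a linear functional $\F\to E$. We use it to generate $E$ by $r(m-1)+1$ elements. We then compare $E$ with the free field $\G$ of Sec.~\ref{sec:potential} to see that these elements are free.

For $d\geq0$, let $R_d\subset T(V)$ be the space of polynomials of degree at most $d$. It is a finite-dimensional $H$-module. By Lemma \ref{lemma:closure}, $T(V)E=\F$. Hence $R_dE=\F$ for large $d$.

\begin{lemma}\label{lemma:gauge}
There are a basis $\W\subset T(V)$ of $\F_E$ and a right $E$-linear map $\phi:\F\to E$ with the following properties:
\begin{itemize}
\item[i)] $1\in\W$, and $\W_d:=\W\cap R_d$ is a basis of $R_dE$ for every $d$;
\item[ii)] $\phi(\W)\subset\{0,1\}$;
\item[iii)] the right $E$-linear map $\Phi:\F\to\Hom_k(B,E)$, $\Phi(a)(b)=\phi(b\cdot a)$, is injective.
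\end{itemize}
\end{lemma}

\begin{proof}
Refine $0\subset R_0\subset R_1\subset\cdots$ to a chain of $B$-modules $0=U_0\subset U_1=k\subset U_2\subset\cdots$ with simple quotients. The spaces $M_l:=U_lE$ are $B$-$E$-bimodules, and $M_l=\F$ for large $l$. We construct the basis and the functional on $M_l$ by induction, keeping $\Phi$ injective on $M_l$. There is nothing to do if $M_l=M_{l-1}$, so assume that $M_l\neq M_{l-1}$.

Put $Y=U_l/U_{l-1}$, $t=\dim_kY$ and $C=\End_B(Y)$. By Lemma \ref{lemma:regular}, $C\otimes E$ is a domain. It is finite-dimensional over $E$, so it is a skew field. Since $B$ acts on $Y$ as the full ring of $C$-linear maps, $Y\otimes E$ is a simple $B$-$E$-bimodule. The natural surjection $Y\otimes E\to M_l/M_{l-1}$ is therefore bijective. We add to the basis elements $w_1,\ldots,w_t\in U_l$ lifting a $k$-basis $\bar w_1,\ldots,\bar w_t$ of $Y$. For $l=1$ we take $w_1=1$. This choice ensures i).

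For $c\in E^t$, let $\phi_c$ be the extension of $\phi$ from $M_{l-1}$ to $M_l$ with $\phi_c(w_i)=c_i$, and let $\Phi_c$ be the associated map. Call $c$ \emph{bad} if $\Phi_c$ is not injective. In that case $\ker\Phi_c$ is a nonzero subbimodule meeting $M_{l-1}$ trivially, so it maps isomorphically onto $M_l/M_{l-1}$. We obtain a $B$-linear map $\sigma:Y\to M_l$ with $w_i-\sigma(\bar w_i)\in M_{l-1}$ and $\phi_c\circ\sigma=0$. Hence
$$
c_i=\phi\bigl(w_i-\sigma(\bar w_i)\bigr)\qquad(i=1,\ldots,t)\;.
$$
The maps $\sigma$ attached to two bad vectors differ by an element of $\Hom_B(Y,M_{l-1})$. So all bad vectors lie in one coset of the image of the right $E$-linear map
$$
\Hom_B(Y,M_{l-1})\to E^t\;,\qquad f\mapsto\bigl(\phi(f(\bar w_i))\bigr)_i\;.
$$
If a bad vector exists, its $\sigma$ shows that $\Hom_B(Y,M_{l-1})$ is a proper subspace of $\Hom_B(Y,\F)$. By Lemma \ref{lemma:density}, its dimension is then less than $t$. A coset of a proper subspace of $E^t$ cannot contain zero and all the standard basis vectors. Thus some $c\in\{0,1\}^t$ is not bad, and the induction continues.
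\end{proof}

\begin{lemma}\label{lemma:schreier}
The skew field $E$ is generated by at most $r(m-1)+1$ elements.
\end{lemma}

\begin{proof}
Let $E_d\subset E$ be the skew field generated by $\phi(R_d)$. By Lemma \ref{lemma:gauge}, $E_0=k$. Since $R_d$ is stable under $B$, we have $\Phi(R_d)\subset\Hom_k(B,E_d)\simeq E_d^{\,r}$.

Take $a\in R_d$ and write $a=\sum_{w\in\W_d}we_w$ with $e_w\in E$. Then $\Phi(a)=\sum_w\Phi(w)e_w$ is a linear system for the $e_w$ with coefficients in $E_d$. It has a unique solution over $E$, because $\Phi$ is injective. By Gaussian elimination, that solution lies in $E_d$. Therefore
\begin{equation}\label{eq:span}
R_dE_d=\W_dE_d\;.
\end{equation}

Put $\W_{-1}=\emptyset$ and $s_d=|\W_d\setminus\W_{d-1}|$. Then $s_0=1$, and $\sum_ds_d=r$ by Prop.~\ref{prop:galois}. We have $R_{d+1}=k+VR_d$ and $V\W_{d-1}\subset R_d$. So, by \eqref{eq:span}, the right $E_d$-space
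$$
R_{d+1}E_d\,/\,R_dE_d
$$
is spanned by the $ms_d$ elements $x_iw$ with $w\in\W_d\setminus\W_{d-1}$. The $s_{d+1}$ elements of $\W_{d+1}\setminus\W_d$ are independent in it. Complete them to a basis by adding at most $ms_d-s_{d+1}$ of the $x_iw$.

The map $\phi$ sends $R_dE_d$ into $E_d$ and $\W$ into $k$. Hence $E_{d+1}$ is generated by $E_d$ and the values of $\phi$ on the added elements. It follows that $E':=\bigcup_dE_d$ is generated by at most
$$
\sum\nolimits_{d\geq0}(ms_d-s_{d+1})=mr-(r-1)
$$
elements.

By \eqref{eq:span}, $\W E'=T(V)E'$. This space contains $1$ and is stable under left multiplication by $V$, so it equals $\F$ by Lemma \ref{lemma:closure}. Since $\W$ is a basis over $E$, we conclude that $E'=E$.
\end{proof}

\begin{rem}
The last two proofs use the freeness of $\F$ only to know that $C\otimes E$ is a skew field and that $[\F:E]=r$. Let $k$ be algebraically closed, and let $H$ act on any skew field $D$ generated by an $m$-dimensional submodule. The same proofs show that $D^H$ is generated by at most $[D:D^H](m-1)+1$ elements. For finite groups, finite generation of the invariants is proved in \cite{DV25}.
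\end{rem}

\begin{lemma}\label{lemma:compare}
There is an embedding $\theta:E\to\G$ such that $\G$ is generated by $\theta(E)$ and $r-1$ further elements.
\end{lemma}

\begin{proof}
Let $\Omega\in\HH=\Hom_k(B,\G)$ be the counit of $B$. The vectors $\xi\in\HH$ with $b\xi=\epsilon(b)\xi$ for all $b\in B$ are exactly those in $\Omega\G$. By \eqref{eq:cov},
\begin{equation}\label{eq:vacuum}
b\,X(a)\Omega=X(b\cdot a)\Omega\qquad(a\in\F,\ b\in B)\;,
\end{equation}
so the map $a\mapsto X(a)\Omega$ is $\F\#B$-linear. In particular, for $e\in E$ we have $X(e)\Omega=\Omega\,\theta(e)$ for a unique $\theta(e)\in\G$. The map $\theta$ is a homomorphism, hence an embedding.

Put $\psi(a)=(X(a)\Omega)(1)$. Then $\psi(1)=1$ and $\psi(ae)=\psi(a)\theta(e)$ for $e\in E$. By \eqref{eq:vacuum}, we also have $(X(a)\Omega)(b)=\psi(b\cdot a)$.

Let $w_1=1,w_2,\ldots,w_r$ be a basis of $\F_E$, and let $\G'\subset\G$ be generated by $\theta(E)$ and $\psi(w_2),\ldots,\psi(w_r)$. Then $\psi(\F)\subset\G'$, and therefore
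\begin{equation}\label{eq:rational}
X(a)\Omega\in B^*\otimes\G'\qquad\text{for all }a\in\F\;.
\end{equation}
By Prop.~\ref{prop:galois}, there are $\tau_i\in\F\#B$ with $\tau_i\cdot w_j=\delta_{ij}$. They act right $\G$-linearly on $\HH$, and $\tau_iX(w_j)\Omega=\delta_{ij}\Omega$. So the $r$ vectors $X(w_j)\Omega$ are independent over $\G$. By \eqref{eq:rational}, they form a basis of $B^*\otimes\G'$ over $\G'$.

For $v\in V$, the operator $X(v)$ sends this basis to the vectors $X(vw_j)\Omega$, which lie in $B^*\otimes\G'$. Hence $X(v)$ preserves $B^*\otimes\G'$. By \eqref{eq:X}, $[v,c]=(X(v)c)(1)\in\G'$ for all $v\in V$ and $c\in B^*$. Thus $\G'=\G$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Part i) is Cor.~\ref{cor:extend}. Part ii) follows from Prop.~\ref{prop:galois} and Lemma \ref{lemma:density}. Two steps remain.

\medskip

\noindent{\bf 1.} Put $N=r(m-1)+1$. By Lemma \ref{lemma:schreier}, $E=\F^B$ is generated by a list $e_1,\ldots,e_N$, where we allow repetitions for the moment. By Lemma \ref{lemma:compare}, $\G$ is generated by $\theta(e_1),\ldots,\theta(e_N)$ and $r-1$ other elements. The total number is
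$$
N+r-1=mr\;,
$$
which is the rank of $\G$. By Prop.~\ref{prop:hopfian}\,ii), these $mr$ elements have dual derivations, and so do the first $N$ of them. By Prop.~\ref{prop:hopfian}\,i), $\theta(e_1),\ldots,\theta(e_N)$ are free generators of $\theta(E)$. Hence $E$ is a free field of rank $N$, which proves iii).

\medskip

\noindent{\bf 2.} Take $B=H$ in Lemma \ref{lemma:gauge}. The map $\Phi:\F\to H^*\otimes E$ is $H$-linear, right $E$-linear and injective. Both sides have dimension $n$ over $E$, so it is bijective. The submodule $W=\Phi^{-1}(H^*\otimes1)$ satisfies iv).
\end{proof}

\end{document}
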